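\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{sectsty}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\sectionfont{\scshape\centering\fontsize{11}{14}\selectfont}
\subsectionfont{\scshape\fontsize{11}{14}\selectfont}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sine}{\mathsf{Sine}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\defeq}{\overset{\mathrm{def}}{=}}

\title{\large\bfseries AN EXACT HALDANE SERIES FOR \(\Sine_\beta\)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
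\maketitle

\begin{abstract}
We prove that Haldane's large-distance expansion of the two-point
function of $\Sine_\beta$ is exact. For every $\beta>0$ each harmonic
is Borel summable, and the series of Borel sums converges to the
correlation function at every distance $r>0$. The error bounds have
absolute constants. They make the BKT asymptotics of Assiotis uniform
in $\beta$ and give the theta function crossover to the crystal as
$\beta\to\infty$.
\end{abstract}

\section{Introduction}
\subsection{Setting and main results}

For $\beta>0$, the circular $\beta$-ensemble is the law of $N$ angles
in $[-\pi,\pi)$ with density proportional to
\[
\prod_{1\le j<k\le N}\left|\ee^{\ii\theta_j}-\ee^{\ii\theta_k}\right|^\beta .
\]
As $N\to\infty$ the points $N\theta_j/(2\pi)$ converge to a stationary
point process of unit intensity. This is $\Sine_\beta$, the bulk limit
of the one-dimensional log-gas, constructed by Killip--Stoiciu
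\cite{KS} and Valk\'o--Vir\'ag \cite{VV}. Its two-point correlation
function $\boldsymbol\rho^{(2)}_\beta$ is continuous \cite{QV,AN}, and
we study
\[
\mathfrak h_\beta(r)\defeq\boldsymbol\rho^{(2)}_\beta(0,r)-1 .
\]

Haldane's theory of quantum fluids \cite{Haldane}, applied to the
log-gas by Forrester \cite{F84}, predicts that for large $r$ this
function is a superposition of harmonics. There should be a
non-oscillating term of order $r^{-2}$ and, for each $m\ge1$, a term of
frequency $2\pi m$ and order $r^{-4m^2/\beta}$, each with its own series
of corrections in $1/r$. For even $\beta$ Forrester obtained such
asymptotics from Selberg-type integrals, see \cite[Chapter~13]{Fbook}.
For rational $\beta$, Ha \cite{Ha} and Lesage--Pasquier--Serban
\cite{LPS} derived finite-dimensional integral formulas from Jack
polynomials. For general $\beta$ the amplitudes of the harmonics were
predicted by Gangardt--Kamenev \cite{GK} with the replica method, see
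also Shashi--Panfil--Caux--Imambekov \cite{SPCI}.

Rigorous results for general $\beta$ are recent. Qu--Valk\'o \cite{QV}
and Dumaz--Malvy \cite{DM} proved polynomial decay bounds.
Assiotis--Najnudel \cite{AN} gave a formula for all correlation
functions, and Li--Qu--Valk\'o--Vir\'ag \cite{LQVV} showed that
$\mathfrak h_\beta(r)$ is analytic in $\beta$. The work closest to ours
is that of Assiotis \cite[Theorem~1.1]{A}, who proved that for fixed
$\beta$, as $r\to\infty$,
\begin{equation}\label{eq:BKT}
\mathfrak h_\beta(r)=
\begin{cases}
-\left(\pi^2\beta r^2\right)^{-1}+o\left(r^{-2}\right),&\beta<2,\\[3pt]
2\Gamma(1+2/\beta)^2(2\pi r)^{-4/\beta}\cos(2\pi r)+o\left(r^{-4/\beta}\right),&\beta>2.
\end{cases}
\end{equation}
The change at $\beta=2$ is the Berezinskii--Kosterlitz--Thouless (BKT)
transition. The complete asymptotic expansion is posed as an open
problem in \cite{A}.

We show that the expansion, once resummed, is an identity valid at all
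distances, and we remove the restriction to fixed $\beta$. Throughout,
\[
\tau\defeq\frac2\beta,\qquad x\defeq2\pi r,\qquad
\tau_+\defeq\max(\tau,1),\qquad\tau_-\defeq\min(\tau,1).
\]
Put $d_0=2$, $A_0=-\tau$ and
\[
d_m\defeq2\tau m^2,\qquad
A_m\defeq\prod_{j=1}^m\frac{\Gamma(1+j\tau)^2}{\Gamma(1-(j-1)\tau)^2},
\qquad m\ge1 .
\]
The $m$th harmonic is
\[
\mathcal G_m(x)\defeq A_m\,\ee^{\ii mx}x^{-d_m}F_m(x),\qquad m\ge0,
\]
where $F_m$ is the explicit expectation \eqref{eq:F} below, taken over a
Laguerre ensemble and an independent $z$-measure.

\begin{thm}\label{thm:main}
For every $\beta>0$ and every $r>0$,
\begin{equation}\label{eq:main}
\mathfrak h_\beta(r)=-\frac{\Re F_0(2\pi r)}{\pi^2\beta r^2}
+2\sum_{m=1}^\infty A_m\,
\frac{\Re\left(\ee^{2\pi\ii mr}F_m(2\pi r)\right)}{(2\pi r)^{4m^2/\beta}} .
\end{equation}
The series converges absolutely and locally uniformly in $r>0$. Moreover,
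\begin{equation}\label{eq:borel}
x^{-d_m}F_m(x)=\frac1{\Gamma(d_m)}\int_0^\infty
\ee^{-xt}t^{d_m-1}B_m(\ii t)\,\dd t,\qquad x>0,
\end{equation}
where $B_m$ is holomorphic on
$\C\setminus\left((-\infty,-1/\tau_+]\cup[1,\infty)\right)$, has
$B_m(0)=1$, and grows subexponentially on the positive imaginary axis.
Thus $x^{-d_m}F_m(x)$ is the Borel sum of its asymptotic expansion at
infinity.
\end{thm}

In particular the formal large-distance expansion determines
$\mathfrak h_\beta$ on all of $(0,\infty)$. For rational $\beta$ only
finitely many $A_m$ are nonzero. For irrational, non-Liouville $\beta$
the reflection formula gives $\log A_m=2\tau m^2\log m+O(m^2)$, so
$\sum_mA_mx^{-d_m}$ diverges for every $x$. The convergence of
\eqref{eq:main} is then due to the factors $F_m$. The next theorem
quantifies it. Write
\[
m_*\defeq\tau_-m,\qquad L_m\defeq\tau_++\tau m=\tau_+(1+m_*).
\]

\begin{thm}\label{thm:uniform}
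There is an absolute constant $C_0$ such that the following hold for
all $\beta>0$.
\begin{enumerate}
\item[(a)] If $m\ge0$ and $x\ge6L_m$, then
$|F_m(x)-1|\le\exp(6d_mL_m/x)-1$.
\item[(b)] If $m_*\ge C_0$ and $x\ge\tau_+/m_*$, then
\[
|\mathcal G_m(x)|\le\exp\left(-\frac{\tau m^2}{C_0\log^5m_*}\right).
\]
\item[(c)] If $M\ge1$ is an integer and $x\ge C_0\tau_+(1+M_*)^2$, then
\[
\left|\mathfrak h_\beta(r)-2\Re\sum_{m=0}^{M-1}\mathcal G_m(x)\right|
\le2\sum_{m\ge M}|\mathcal G_m(x)|
\le\left(2+\frac1{\tau M}\right)\left(\frac{2L_M}x\right)^{2\tau M^2}.
\]
\end{enumerate}
\end{thm}

We have not optimised the power of the logarithm in (b). For fixed
$\beta$, parts (a) and (c) with $M=2$ give \eqref{eq:BKT} with a power
saving. General $M$, together with Watson's lemma in \eqref{eq:borel},
gives the expansion to all orders. Since $C_0$ is absolute, $\beta$ may
also vary with $r$.

\begin{cor}\label{cor:crossover}
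\begin{enumerate}
\item[(a)] For each $\beta_0<2$, we have
$\pi^2\beta r^2\mathfrak h_\beta(r)\to-1$ as $\beta r\to\infty$,
uniformly in $0<\beta\le\beta_0$.
\item[(b)] Let $\mathfrak q=(2\pi\ee^{\gamma_{\mathrm E}}r)^{-4/\beta}$,
where $\gamma_{\mathrm E}$ is Euler's constant. There is an absolute
constant $C$ such that, for all $\beta\ge2$ and $r\ge C$,
\[
\left|\boldsymbol\rho^{(2)}_\beta(0,r)
-\sum_{m\in\Z}\mathfrak q^{m^2}\ee^{2\pi\ii mr}\right|
\le\frac C{\log r}\left(\frac1\beta+\frac1r\right)
\sum_{m\in\Z}\mathfrak q^{m^2}.
\]
\end{enumerate}
\end{cor}

Part (b) shows that at low temperature crystalline order is lost on the
scale $\log r\asymp\beta$. On that scale all harmonics contribute and
\eqref{eq:BKT} does not hold uniformly. The theta function is the
profile suggested by the harmonic lattice approximation, for which see
Sen--Bhaduri \cite{SB}.

\subsection{On the proof}

The proof in \cite{A} rests on the moment equations of Qu--Valk\'o. We
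start instead, as in \cite{Ha,LPS}, from the Jack expansion of the
structure function. For arbitrary $\beta$ its limit is an integral over
the Thoma cone, whose points are scaled Young diagrams with infinitely
many rows and columns. The measure is a $z$-measure in the sense of
Kerov \cite{Kerov} and Borodin--Olshanski \cite{BO}, restricted to
diagrams whose rows are all shorter than $1$. We derive this version of
Ha's formula in Section~\ref{sec:rep}.

We remove the restriction by inclusion--exclusion with phases. If $n$
rows are longer than $1$, then
\begin{equation}\label{eq:sieve}
\one_{n=0}=\prod_{j=1}^n\left(1-\ee^{-2\pi\ii\tau(j-1)}\right)
=\sum_{J\subset\{1,\ldots,n\}}\prod_{j\in J}\left(-\ee^{-2\pi\ii\tau(j-1)}\right).
\end{equation}
With these particular phases, the terms with $|J|=m$ add up to the
boundary value of a holomorphic function. The contour can then be
rotated, and the result is $\mathcal G_m$. This proves the identity for
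imaginary $x$.

The main difficulty is to continue it to real $x$, which requires a
bound on $\mathcal G_m(x)$ for $m$ much larger than $x$. In
Section~\ref{sec:sum} we rotate the contour only by an angle of order
$1/m_*$, and compare the rotated integral with the positive, unrotated
one by subharmonicity. What remains is to show that diagrams with $m$
long rows are very unlikely. This is Lemma~\ref{lem:moment}, proved by
giving the parameter of the $z$-measure an imaginary part. The same
lemma gives the growth bound on $B_m$.

\section{The \texorpdfstring{$z$}{z}-measure representation}\label{sec:rep}

In this section $\tau$ is fixed and constants may depend on it.

\subsection{The Thoma cone and a Palm formula}

A box $(i,j)$ of a Young diagram $\lambda$ has content
$c=j-1-\tau(i-1)$. We write $\prod_\lambda$ and $\sum_\lambda$ for
products and sums of functions of $c$ over the boxes of $\lambda$; a
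prime omits the box $(1,1)$. Let $H_\lambda$ and $H'_\lambda$ be the
products over the boxes of $\lambda_i-j+\tau(\lambda'_j-i)+\sigma$, with
$\sigma=1$ and $\sigma=\tau$ respectively, and let $(z)_n$ be the rising
factorial. For $|\lambda|=n\ge1$ put
\begin{equation}\label{eq:z}
M^{(n)}_{z,z'}(\lambda)\defeq
\frac{\tau\,n!}{(1+zz'/\tau)_{n-1}}\,
\frac{\prod'_\lambda(z+c)(z'+c)}{H_\lambda H'_\lambda}.
\end{equation}
These weights sum to one and form a coherent system
\cite[Propositions~1.1 and~1.5]{BO}. Both statements are rational
identities in $z,z'$, so they also hold at $z=z'=0$. The weights are
nonnegative when $z'=\bar z$.

A point $\omega$ of the Thoma cone consists of \emph{rows}
$a_1\ge a_2\ge\cdots\ge0$, \emph{columns} $b_1\ge b_2\ge\cdots\ge0$ and a
mass $|\omega|$, with $\gamma\defeq|\omega|-\sum a_i-\sum b_j\ge0$. The
topology is that of coordinatewise convergence, and the sets
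$\{|\omega|\le K\}$ are compact. We write $k\omega$ for a dilation, and
$\omega\cup\omega'$ for the point obtained by pooling rows and columns
and adding masses. A vector of positive numbers is identified with the
point having these rows and nothing else. Symmetric functions become
continuous functions on the cone through
\[
p_1(\omega)=|\omega|,\qquad
p_k(\omega)=\sum_ia_i^k+(-\tau)^{k-1}\sum_jb_j^k,\quad k\ge2 .
\]
A diagram $\lambda$ defines a point $\omega(\lambda)$ of mass $|\lambda|$,
with $a_i=(\lambda_i-i+\frac12)_+$ and $b_j=(\lambda'_j-j+\frac12)_+$.
Let $P_\lambda$ be the Jack function with Macdonald parameter $1/\tau$.

We apply the theorem of Kerov--Okounkov--Olshanski \cite{KOO} on coherent
systems, in the form \cite[Theorems~1.6 and~1.8]{BO}, with $z=z'=-m\tau$
and $m=0,1,\ldots$. It states that the law of $\omega(\lambda)/n$ under
$M^{(n)}_{z,z}$ converges weakly to a probability measure $\Pi_m$ on
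$\{|\omega|=1\}$, and that
\begin{equation}\label{eq:KOO}
M^{(n)}_{-m\tau,-m\tau}(\lambda)=\frac{n!}{H_\lambda}\int P_\lambda(\omega)\,\Pi_m(\dd\omega).
\end{equation}
Define measures $\Lambda_m$ on the cone by
\[
\int f\,\dd\Lambda_m\defeq\int_0^\infty\!\!\int f(k\omega)\,\Pi_m(\dd\omega)\,
\frac{k^{\tau m^2-1}}{\Gamma(\tau m^2)}\,\dd k,
\]
with the Gamma factor omitted when $m=0$. Their discrete counterparts are
\[
W_0(\lambda)\defeq\frac{\tau\prod'_\lambda c^2}{H_\lambda H'_\lambda}\quad(\lambda\ne\varnothing),
\qquad
W_m(\lambda)\defeq\frac{\prod_\lambda(c-m\tau)^2}{H_\lambda H'_\lambda}\quad(m\ge1).
\]
On diagrams of size $n$ these have total mass $1/n$ and
$(\tau m^2)_n/n!$ respectively. Hence the measures giving mass
$N^{-\tau m^2}W_m(\lambda)$ to $\omega(\lambda)/N$ converge vaguely to
$\Lambda_m$, away from the vertex if $m=0$.

Finally let
$\nu_\omega=\gamma\delta_0+\sum_i\mathrm{Leb}_{[0,a_i]}
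+\tau^{-1}\sum_j\mathrm{Leb}_{[-\tau b_j,0]}$, a measure of mass
$|\omega|$. With principal branches, put
\begin{gather*}
g_\omega(u)\defeq\int\frac{\nu_\omega(\dd t)}{u-t}
=\frac\gamma u-\sum_i\log\left(1-\frac{a_i}u\right)
+\frac1\tau\sum_j\log\left(1+\frac{\tau b_j}u\right),\\
w_m(u;\omega)\defeq u^{-(2m-1)\tau-1}\ee^{-2\tau g_\omega(u)} .
\end{gather*}
For $u>0$ we use boundary values from the lower half-plane, so that
\begin{equation}\label{eq:phase}
\Im g_\omega(u)=\pi\,\#\{i:a_i>u\}
\end{equation}
whenever $u$ is not a row. If $\omega(\lambda)/N\to\omega$, then
$N^{-1}\sum_\lambda\delta_{c/N}\to\nu_\omega$ weakly. Indeed the masses
converge, and for each $\delta>0$ the boxes with $|c|>\delta N$ lie in a
bounded number of the longest rows and columns. Consequently, for real $y$,
\begin{equation}\label{eq:prodlimit}
\prod\nolimits_\lambda\left(1+\frac y{u_N-c}\right)\longrightarrow\ee^{yg_\omega(u)}
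\qquad\text{if }\ \frac{u_N}N\to u>a_1(\omega).
\end{equation}

The next lemma says that deleting a row turns $\Lambda_m$ into
$\Lambda_{m+1}$. Put $\Delta(u)=\prod_{l<l'}|u_l-u_{l'}|$ and
\[
\kappa_0\defeq\Gamma(1+\tau),\qquad
\kappa_m\defeq\frac{\Gamma(\tau)}{\Gamma(-m\tau)^2}\quad(m\ge1),\qquad
D_m\defeq\kappa_0\cdots\kappa_{m-1},\quad D_0\defeq1 .
\]

\begin{lem}\label{lem:palm}
Let $m\ge0$ and $n\ge1$. On $\{a_n>0\}$ write $\omega=u\cup\omega'$, where
$u=(a_1,\ldots,a_n)$. In these coordinates $\Lambda_m$ is
\begin{equation}\label{eq:peel}
\kappa_m\cdots\kappa_{m+n-1}\,\one_{u_1>\cdots>u_n>a_1(\omega')}\,
\Delta(u)^{2\tau}\prod_{l=1}^nw_{m+n}(u_l;\omega')\,\dd u\,\Lambda_{m+n}(\dd\omega').
\end{equation}
Moreover, for $m\ge1$ and measurable $f(u,\omega)\ge0$ symmetric in $u$,
\begin{multline}\label{eq:palm}
\int\sum_{|J|=m}f(a_J,\omega\setminus a_J)\,\Lambda_0(\dd\omega)\\
=\frac{D_m}{m!}\int_{\R_+^m}\!\int f(u,\omega)\,\Delta(u)^{2\tau}
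\prod_{l=1}^m|w_m(u_l;\omega)|\,\Lambda_m(\dd\omega)\,\dd u,
\end{multline}
where $J$ runs over sets of indices of nonzero rows.
\end{lem}

\begin{proof}
Let $\lambda$ have first row $\ell$ and remaining rows $\mu$. The contents
of $\mu$ are shifted by $-\tau$ inside $\lambda$, and its hooks are
unchanged. For the hooks of the first row, telescoping down each column
of $\mu$ gives
\[
\prod_{j=1}^\ell(\ell-j+\tau\mu'_j+\sigma)
=(\sigma)_\ell\prod\nolimits_\mu\left(1+\frac\tau{\ell-1+\sigma-c}\right).
\]
Therefore
\begin{equation}\label{eq:discrete}
W_m(\lambda)=K_m(\ell)\,W_{m+1}(\mu)
\prod_{\sigma=1,\tau}\prod\nolimits_\mu\left(1+\frac\tau{\ell-1+\sigma-c}\right)^{-1},
\end{equation}
where
\[
K_0(\ell)=\frac{\tau(\ell-1)!^2}{\ell!\,(\tau)_\ell},\qquad
K_m(\ell)=\frac{(-m\tau)_\ell^2}{\ell!\,(\tau)_\ell}\quad(m\ge1).
\]
In all cases $\ell^{(2m+1)\tau+1}K_m(\ell)\to\kappa_m$. The double product
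in \eqref{eq:discrete} lies in $[0,1]$; define it to be zero if
$\mu_1>\ell$. Suppose that $\ell/N\to u>0$ and $\omega(\mu)/N\to\omega'$.
By \eqref{eq:prodlimit} the double product tends to
$\one_{u>a_1(\omega')}\ee^{-2\tau g_{\omega'}(u)}$, unless
$u=a_1(\omega')$. This exceptional set is null for
$\dd u\otimes\Lambda_{m+1}$. We may thus pass to the limit in
\eqref{eq:discrete} against continuous functions with compact support in
$\{a_1>0\}$, which gives \eqref{eq:peel} for $n=1$. The general case
follows by induction from
\begin{equation}\label{eq:wshift}
|w_m(u;a\cup\omega)|=|u-a|^{2\tau}|w_{m+1}(u;\omega)|,\qquad a>0 .
\end{equation}

To prove \eqref{eq:palm}, fix $n\ge m$. On the left keep the sets with
$\max J=n$, and apply \eqref{eq:peel} to $n$ rows. On the right keep the
region where exactly $n-m$ rows of $\omega$ exceed $\min_lu_l$, and apply
\eqref{eq:peel} to these rows. By \eqref{eq:wshift} the two expressions
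coincide. Now sum over $n$.
\end{proof}

\subsection{The structure function}

For rational $\beta$, the next proposition corresponds to the integral
formula of \cite{Ha,LPS}.

\begin{prop}\label{prop:structure}
The integral
\[
\mathcal G(x)\defeq\tau\int_{\{a_1<1\}}|\omega|^2\,
\ee^{\ii x|\omega|}\,\ee^{(1-\tau)g_\omega(1)}\,\Lambda_0(\dd\omega)
\]
converges absolutely for $\Im x>0$, and
$\mathfrak h_\beta(r)=\lim_{\varepsilon\downarrow0}2\Re\,\mathcal G(2\pi r+\ii\varepsilon)$
for every $r>0$.
\end{prop}

\begin{proof}
\textbf{Step 1. The limit in Fourier space.}
Let $S_N(n)=N^{-1}\E|\sum_j\ee^{\ii n\theta_j}|^2$ in the circular
ensemble. Expand $p_n$ in Jack polynomials with Macdonald parameter
$\tau$ and use their orthogonality on the torus, see
\cite[VI.10]{Mac} and \cite[Section~4.1]{JM}. After transposing the
diagrams, the resulting formula reads
\[
S_N(n)=\frac{\tau n^2}N\sum_{|\lambda|=n}W_0(\lambda)\,\mathcal N(\lambda),
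\qquad
\mathcal N(\lambda)\defeq\one_{\lambda_1\le N}
\prod\nolimits_\lambda\left(1+\frac{1-\tau}{N-1+\tau-c}\right),
\]
for $n\ge1$. We claim that, for continuous $f$ with support in $[0,K]$,
\begin{equation}\label{eq:Slimit}
\frac1N\sum_{n\ge1}S_N(n)f\left(\frac nN\right)\longrightarrow
\tau\int_{\{a_1<1\}}|\omega|^2f(|\omega|)\,\ee^{(1-\tau)g_\omega(1)}\,\Lambda_0(\dd\omega).
\end{equation}
By \eqref{eq:prodlimit}, $\mathcal N$ has the required limit off the set
$\{a_1=1\}$, which is null by \eqref{eq:peel}. The factor $|\omega|^2$
removes the singularity at the vertex. It remains to check that
$\mathcal N$ is uniformly integrable for the weights
$(|\lambda|/N)^2W_0(\lambda)$ on $|\lambda|\le KN$.

If $\tau\ge1$, then $0\le\mathcal N\le1$. Let $\tau<1$, and suppose that
exactly $j$ rows of $\lambda$ exceed $N/2$, so that $j\le2K$. Each box
in the other rows contributes a factor $1+O(1/N)$. For $\lambda_1\le N$
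we get
\[
\mathcal N(\lambda)\le C\prod_{i\le j}\prod_{l=1}^{\lambda_i}\frac{N-l+1}{N-l+\tau}
\le C\prod_{i\le j}\left(\frac N{N+1-\lambda_i}\right)^{1-\tau}.
\]
For $j\ge1$, iterate \eqref{eq:discrete}. The diagrams with prescribed
$\lambda_1,\ldots,\lambda_j>N/2$ have total $W_0$-weight at most
\[
\prod_{i\le j}K_{i-1}(\lambda_i)\sum_{|\mu|\le KN}W_j(\mu)\le CN^{-j}.
\]
So the $p$th moment of $\mathcal N$ is bounded for $1<p<1/(1-\tau)$,
and \eqref{eq:Slimit} follows.

\textbf{Step 2. Fourier inversion.}
Let $\rho_N(t)$ be the $N$-periodic pair correlation of the points
$N\theta_j/(2\pi)$. It converges vaguely to $1+\mathfrak h_\beta$ by
\cite[Proposition~2.15]{AN}. In particular the number of points in
$[0,1]$ has bounded second moment. By rotation invariance and
Cauchy--Schwarz, the integrals of $\rho_N$ over all unit intervals are
then uniformly bounded, and so are those of $1+\mathfrak h_\beta$.

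Let $\chi$ be smooth, nonincreasing and compactly supported on
$[0,\infty)$, with $\chi(0)=1$. For $R\ge1$ put
\[
f(k)=\ee^{-\varepsilon k}\chi(k/R),\qquad
\varphi(t)=\int_\R f(|k|)\ee^{2\pi\ii k(r-t)}\,\dd k .
\]
Then $|\varphi(t)|\le C/(1+t^2)$, uniformly in $R$. Poisson summation gives
\[
\sum_{j\in\Z}\varphi(jN)+\int_\R\varphi\,(\rho_N-1)
=\frac2N\sum_{n\ge1}S_N(n)f\left(\frac nN\right)\cos\frac{2\pi nr}N .
\]
Let $N\to\infty$ and then $R\to\infty$. For $r=0$, monotone convergence
shows that $\mathcal G(\ii\varepsilon)<\infty$. For general $r$, dominated
convergence then gives
\[
2\Re\,\mathcal G(2\pi r+\ii\varepsilon)=\frac{2\varepsilon}{\varepsilon^2+4\pi^2r^2}
+\int_\R\frac{2\varepsilon\,\mathfrak h_\beta(t)}{\varepsilon^2+4\pi^2(r-t)^2}\,\dd t .
\]
As $\mathfrak h_\beta$ is continuous, the right side tends to
$\mathfrak h_\beta(r)$ for $r>0$.
\end{proof}

\section{The harmonics}\label{sec:harmonics}
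\subsection{A uniform exponential moment bound}

From now on $C,C_1,C_2,\ldots$ are absolute constants unless stated
otherwise. We measure the size of $\omega$ by
\[
X(\omega)\defeq\int\frac{\nu_\omega(\dd t)}{1+|t|}
=\gamma+\sum_i\log(1+a_i)+\frac1\tau\sum_j\log(1+\tau b_j).
\]
This quantity is additive under unions, increases under dilation, and is
at most $|\omega|$. At most $3X(\omega)$ rows of $\omega$ exceed $1/2$.

\begin{lem}\label{lem:moment}
For all $\tau>0$, $m\ge0$, $k>0$ and $q\ge\max(\tau_+,\tau m)$,
\[
\int\ee^{qX(k\omega)}\,\Pi_m(\dd\omega)
\le\exp\left(\frac{Cq^2}\tau\log^5(3+\tau_-k)\right).
\]
\end{lem}

\begin{proof}
We sample a finite diagram from $\omega$ and show that a large value of
$X$ forces it to have many boxes of small content. Such diagrams are
rare, because they become much more likely when $z$ is given an
imaginary part. Write $Z_\sigma(\lambda)$ for the number of boxes with
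$|c|\le\sigma$.

\textbf{Step 1. Sampling a diagram.}
The Cauchy identity and the specialisation formula
\cite[VI.(10.25)]{Mac} give
\begin{equation}\label{eq:cauchy}
\sum_{\mu}\frac{P_\mu}{H_\mu}\prod\nolimits_\mu(1+tc)
=\exp\sum_{j\ge1}\frac{t^{j-1}p_j}j ,
\end{equation}
where the sum on the left runs over all diagrams. The skew functions
$P_{\lambda/\mu}$ are nonnegative on the cone. For one row or one column
this follows from the branching rule and duality \cite[VI.5, VI.7]{Mac},
and finite unions of these are dense. Hence
$\pi_\omega(\lambda)\defeq\ee^{-|\omega|}P_\lambda(\omega)/H_\lambda$ is a
probability measure, under which $|\lambda|$ is Poisson with mean
$|\omega|$. We need three facts.

First, $\pi_{\omega\cup\omega'}$ dominates $\pi_\omega$ for the inclusion
order. A coupling is given by the weights
$\ee^{-|\omega|-|\omega'|}P_\mu(\omega)P_{\lambda/\mu}(\omega')/H_\lambda$
on pairs $\mu\subset\lambda$. Its $\mu$-marginal is identified by comparing
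coefficients of $P_\mu(\omega)$ in $\ee^{p_1(\omega\cup\omega')}$.

Second, with all power sums evaluated at $\omega$,
\begin{equation}\label{eq:second}
\E_{\pi_\omega}\sum\nolimits_\lambda c^2=\frac{p_3}3+\frac{\tau p_1^2+(1-\tau)p_2}2 .
\end{equation}
To see this, let $e_1,e_2$ be the first two elementary symmetric
functions of the contents. By \eqref{eq:cauchy},
$\E e_2=p_2^2/8+p_3/3$. Also $e_1$ is the eigenvalue on $P_\lambda$ of the
Laplace--Beltrami operator \cite[Section~3]{Stanley}
\[
\frac12\sum_{i,j\ge1}\left(ij\,p_{i+j}\partial_{p_i}\partial_{p_j}
+\tau(i+j)p_ip_j\partial_{p_{i+j}}\right)
+\frac{1-\tau}2\sum_{i\ge1}i(i-1)p_i\partial_{p_i}.
\]
Applying it twice to $\ee^{p_1}$ gives
$\E e_1^2=p_2^2/4+p_3+(\tau p_1^2+(1-\tau)p_2)/2$. Now use
$\sum_\lambda c^2=e_1^2-2e_2$.

Third, every diagram satisfies
\begin{equation}\label{eq:unimodal}
Z_\sigma\ge\frac\sigma{4\sigma'}Z_{\sigma'},\qquad\tau_+\le\sigma\le\sigma'.
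\end{equation}
Indeed, group the boxes with $c\ge0$ by rows and those with $c<0$ by
columns. In each group the values $|c|$ form an arithmetic progression
with step $h\in\{1,\tau\}$ starting in $[0,h]$. If it has $n$ terms, at
least $\min(n,\sigma/(2h))$ of them are at most $\sigma$, and at most
$\min(n,2\sigma'/h)$ of them are at most $\sigma'$.

\textbf{Step 2. Large $X$ forces small contents.}
By monotonicity in $k$ we may assume $\tau_-k\ge3$. Put
$\ell=\log(\tau_-k)\ge1$ and $J=\lceil2\ell\rceil$, and let $|\omega|=k$.
Define the width of a row $a$ to be $a$, and that of a column $b$ to be
$\tau b$. A part of width $w$ contributes to $X$ its mass times
$w^{-1}\log(1+w)$. Let $\omega_0$ consist of $\gamma$ and the parts of
width at most $1$. For $1\le j\le J$, let $\omega_j$ consist of the parts
with width in $(\ee^{j-1},\ee^j]$. The remaining parts contribute at most
$k\ee^{-J/2}\le1/\tau_-$, since $\log(1+w)\le\sqrt w$. Hence, with $C_1\ge1$,
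\begin{equation}\label{eq:XY}
X(\omega)\le C_1\ell^2Y+\frac1{\tau_-},\qquad
Y\defeq\max_{0\le j\le J}\ee^{-j}|\omega_j| .
\end{equation}
Choose $j$ attaining the maximum and put $S=\tau k\ee^j$, so that
$S\ge\max(\tau_+,\tau Y)$. The dilated point $\tau k\,\omega_j$ has
$p_1=SY$ and $|p_i|\le S^{i-1}p_1$. For this point the right side of
\eqref{eq:second} is at most $\frac43S^2p_1$, and Markov's inequality
gives $\E Z_{2S}\ge\frac23SY$. Domination, \eqref{eq:unimodal} and
Jensen's inequality now yield
\begin{equation}\label{eq:lower}
\E_{\pi_{\tau k\omega}}2^{Z_\sigma}\ge2^{\sigma Y/12},
\qquad\tau_+\le\sigma\le\tau k .
\end{equation}

\textbf{Step 3. An imaginary shift of the parameter.}
Let $\omega/k$ have law $\Pi_m$ and sample $\lambda$ from
$\pi_{\tau k\omega}$. Then $|\lambda|$ is Poisson with mean $K=\tau k^2$.
By \eqref{eq:KOO}, given $|\lambda|=n$ the law of $\lambda$ is
$M^{(n)}_{z,z}$, with $z=-m\tau$. Let $\sigma\ge\max(\tau_+,\tau m)$ and
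$t=4\sigma^2/\tau\ge4$. A box with $|c|\le\sigma$ has
$|c+z+2\ii\sigma|^2\ge2(c+z)^2$. So \eqref{eq:z} gives
\[
2^{Z_\sigma(\lambda)-1}M^{(n)}_{z,z}(\lambda)
\le\frac{(1+\tau m^2+t)_{n-1}}{(1+\tau m^2)_{n-1}}\,
M^{(n)}_{z+2\ii\sigma,z-2\ii\sigma}(\lambda).
\]
The fraction is at most $(1+t)_n/n!\le\rho^{-n}(1-\rho)^{-1-t}$ for every
$0<\rho<1$. Sum over $\lambda$, take $\rho=K/(K+t)$ and average over $n$.
Since $K/t\le(\tau_-k)^2$, we obtain
\begin{equation}\label{eq:upper}
\E\,2^{Z_\sigma}\le2\ee^t(1+K/t)^{1+t}\le\exp\left(C\sigma^2\ell/\tau\right).
\end{equation}

Now take $\sigma=20C_1\ell^2q$. If $\sigma>\tau k$, then
$qX\le qk\le q\sigma/\tau$ and the lemma is immediate. Otherwise
\eqref{eq:XY} gives $\ee^{qX}\le\ee^{q^2/\tau}2^{\sigma Y/12}$, and we
conclude by \eqref{eq:lower} and \eqref{eq:upper}.
\end{proof}

To take boundary values we shall also need to integrate the singular
weight
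\[
\Xi(\omega)\defeq\prod_{i:\,a_i>1/2}\max\left(1,|1-a_i|^{\tau_--1}\right).
\]

\begin{lem}\label{lem:singular}
For all $m\ge0$ and $q,\varepsilon>0$,
\[
\int(m+|\omega|)^2\,\ee^{qX(\omega)-\varepsilon|\omega|}\,\Xi(\omega)\,\Lambda_m(\dd\omega)<\infty .
\]
\end{lem}

\begin{proof}
Here constants depend on $\tau,m,q,\varepsilon$. On $\{a_1\le1/2\}$ we have
$\Xi=1$, and Lemma~\ref{lem:moment} suffices. On the complement we may
drop the polynomial factor after decreasing $\varepsilon$.

Suppose that exactly $n\ge1$ rows exceed $1/2$. Apply \eqref{eq:peel} to
them and symmetrise in $u$. Fix $\omega'$ and put $L=n+|\omega'|$. Without
$\Xi$, the integrand depends on one variable $u>1/2$ as
$f(u)=|Q(u)|^{2\tau}\ee^{\psi(u)}$. Here $Q$ is a real polynomial of degree
$n-1$, and $|\psi'|\le CL$ on $I=[1-1/(4L),1+1/(4L)]$. By Markov's
inequality for polynomials, $|Q|\ge\frac12\max_I|Q|$ on a subinterval of
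$I$ of length $|I|/(4n^2)$. Thus $\max_If\le CL^3\int_If$, and
\[
\int_{1/2}^\infty f(u)\max\left(1,|1-u|^{\tau_--1}\right)\dd u
\le CL^3\int_{1/2}^\infty f(u)\,\dd u .
\]
Applying this to each variable in turn replaces $\Xi$ by
$(CL^3)^n\le\exp(CX(\omega)\log(3+|\omega|))$. By Lemma~\ref{lem:moment},
the integral over $\{a_1>1/2\}$ is at most
\[
C\int_{1/2}^\infty\exp\left(C\log^7(3+k)-\varepsilon k\right)k^{\tau m^2-1}\,\dd k<\infty .
\qedhere
\]
\end{proof}

\subsection{Borel summation}

For $m\ge1$, let $\omega$ have law $\ee^{-|\omega|}\Lambda_m(\dd\omega)$.
Let $s\in\R_+^m$ be an independent Laguerre ensemble, with density
\[
\frac1{\mathcal Z_m}\Delta(s)^{2\tau}\prod_{l=1}^ms_l^{\tau-1}\ee^{-s_l},
\qquad
\mathcal Z_m=\prod_{j=1}^m\frac{\Gamma(j\tau)\Gamma(1+j\tau)}{\Gamma(1+\tau)} .
\]
The value of $\mathcal Z_m$ is the Laguerre form of Selberg's integral
\cite[Chapter~4]{Fbook}. For $m=0$ there is no $s$, and $\omega$ has law
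$|\omega|^2\ee^{-|\omega|}\Lambda_0(\dd\omega)$. In both cases put
$T=|\omega|+\sum_ls_l$. By homogeneity, $T$ is a Gamma variable of shape
$d_m$ and is independent of $(s,\omega)/T$. Define
$\Phi_0(k)=\ee^{(1-\tau)g_\omega(1/k)}$ and, for $m\ge1$,
\[
\Phi_m(k)\defeq\left(1+\frac{kT}m\right)^2\ee^{(1-\tau)g_\omega(1/k)}
\prod_{l=1}^m\frac{\ee^{-2\tau g_\omega(s_l+1/k)}}{(1+ks_l)^{(2m-1)\tau+1}} .
\]
The functions in Theorem~\ref{thm:main} are
\begin{equation}\label{eq:F}
F_m(x)\defeq\E\left[\Phi_m(\ii/x)\right],\qquad
B_m(k)\defeq\E\left[\Phi_m(k/T)\right].
\end{equation}

\begin{prop}\label{prop:borel}
The expectation $F_m(x)$ converges absolutely for every $x>0$. Formula
\eqref{eq:borel} holds, and $B_m$ has the properties stated in
Theorem~\ref{thm:main}. The function $\mathcal G_m$ extends holomorphically
to $|\arg x|<\pi$. If $\Re v>0>\Im v$ and $\Im(x/v)>0$, then
\begin{multline}\label{eq:rotated}
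\mathcal G_m(x)=\ee^{-\ii\pi\tau m^2}\frac{\tau D_m}{m!}
\int_{\R_+^m}\!\int\left(m+\frac Tv\right)^2\ee^{\ii x(m+T/v)}\,\ee^{(1-\tau)g_\omega(v)}\\
\times\Delta(s)^{2\tau}\prod_{l=1}^m\left(\frac{s_l}v\right)^{\tau-1}
w_m(v+s_l;\omega)\,\Lambda_m(\dd\omega)\,\dd s .
\end{multline}
\end{prop}

\begin{proof}
Since $g_{t\omega}(tu)=g_\omega(u)$, the variable $\Phi_m(k/T)$ equals
$\Phi_m(k)$ evaluated at $(s,\omega)/T$. When $T=1$ we have
\[
g_\omega(s_l+1/k)=\int\frac{k\,\nu_\omega(\dd t)}{1+k(s_l-t)},
\qquad-1\le s_l-t\le\tau_+ ,
\]
and likewise with $0$ in place of $s_l$. So $\Phi_m(k/T)$ is holomorphic
on the stated domain, with deterministic local bounds, and equals $1$ at
$k=0$.

For real $a$ and nonreal $u$, both $|1-a/u|$ and its reciprocal
$|1+a/(u-a)|$ are at most $1+|a|/|\Im u|$. Hence
$|\Re g_\omega(u)|\le X(\omega/|\Im u|)$. Let $\Im k>0$ and put
$K=1/|\Im(1/k)|=|k|/\sin(\arg k)$. With constants depending on $\tau$
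and $m$, we get
\[
|\Phi_m(k/T)|\le(1+K)^C\exp\left(CX(K\omega/|\omega|)\right).
\]
As $\omega/|\omega|$ has law $\Pi_m$, Lemma~\ref{lem:moment} gives
$\E|\Phi_m(k/T)|\le\exp(C\log^5(3+K))$.

Conditioning on $T$ now proves absolute convergence and \eqref{eq:borel}.
The same bound lets us rotate the contour, so that
\[
\mathcal G_m(x)=\frac{A_m\ee^{-\ii\pi d_m/2}}{\Gamma(d_m)}
\int_0^{\ee^{\ii\phi}\infty}\ee^{\ii x(m+k)}k^{d_m-1}B_m(k)\,\dd k
\]
whenever $0<\phi<\pi$ and $0<\phi+\arg x<\pi$. This gives the holomorphic
extension. Take $\phi=-\arg v$ and $k=T/v$, and recombine $T$ with the
normalised variables. The result is \eqref{eq:rotated}, because for
$m\ge1$ the Gamma recurrence gives $A_m=\tau m^2D_m\mathcal Z_m/m!$.
\end{proof}

\begin{rmk}
For $m\ge1$ we have $\E|\omega|=\E\sum_ls_l=\tau m^2$, which gives
\[
F_m(x)=1+4\ii\tau m(1-\tau m^2)x^{-1}+O(x^{-2}).
\]
All further coefficients are finite combinations of Laguerre moments and
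the moments \eqref{eq:KOO}. At $\beta=2$ we have $F_0=1$ and $A_m=0$ for
$m\ge2$. Also $\Pi_1$ is carried by a single column, so that $\Phi_1=1$.
Then \eqref{eq:main} is the sine-kernel formula
$\mathfrak h_2(r)=2(\cos x-1)/x^2$.
\end{rmk}

\section{Convergence and identification of the series}\label{sec:sum}

We first bound the high harmonics in a sector containing both the
positive real axis and the positive imaginary axis.

\begin{prop}\label{prop:high}
There is an absolute constant $C_2$ such that
\[
|\mathcal G_m(x)|\le\exp\left(-\frac{\tau m^2}{C_2\log^5m_*}\right)
\]
whenever $m_*\ge C_2$, $|x|\ge\tau_+/m_*$ and $0\le\arg x\le2\pi/3$.
\end{prop}

\begin{proof}
We use \eqref{eq:rotated} with $v$ close to $1$. After two modifications
its integrand becomes the density in the Palm formula \eqref{eq:palm},
and Lemma~\ref{lem:moment} applies. Throughout, $m_*$ exceeds a large
absolute constant. Put
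\[
\eta\defeq\frac1{m_*},\qquad v_0\defeq1-\ii\eta,\qquad
\varepsilon\defeq\frac{\tau_+}{4m_*^2},\qquad X=X(\omega).
\]
Note that $\tau m=\tau_+m_*\ge1$. We call a factor \emph{admissible} if it
is at most
\[
\mathcal E\defeq\exp\left(C\tau_+(m+X)\log m_*\right),
\]
where $C$ may increase from line to line.

\textbf{Step 1. Elementary factors.}
Let $a_1,\ldots,a_n$ be the rows of $\omega$ exceeding $1/2$, so that
$n\le3X$, and let $\omega^\flat$ be the rest of $\omega$. For $\Re u\ge5/8$
and $t\le1/2$ we have $|u-t|\ge(1+|t|)/12$. Hence
\begin{equation}\label{eq:flat}
|g_{\omega^\flat}(u)|+|g'_{\omega^\flat}(u)|\le CX,\qquad\Re u\ge5/8 .
\end{equation}
By \eqref{eq:wshift},
\begin{equation}\label{eq:split}
\log|w_m(u;\omega)|=\log|w_{m+n}(u;\omega^\flat)|+2\tau\sum_{i\le n}\log|u-a_i| .
\end{equation}
The first term on the right is harmonic for $\Re u>1/2$. By
\eqref{eq:flat}, its gradient is at most $C\tau(m+X)$ for $\Re u\ge5/8$.

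The assumptions on $x$ give $|\ee^{\ii mx}|\le1$ and
$\Im(x/v_0)\ge|x|\eta/(1+\eta^2)\ge2\varepsilon$. The factors
$\tau(m+T)^2\ee^{-\varepsilon T}$ and $|v_0|^{(1-\tau)m}$ are admissible. So
is $|\ee^{(1-\tau)g_\omega(v_0)}|$, by \eqref{eq:flat} and the bounds
$\eta/2\le|1-a_i/v_0|\le1+a_i$. Therefore
\begin{equation}\label{eq:step1}
|\mathcal G_m(x)|\le\frac{D_m}{m!}\int\mathcal E\,\ee^{-\varepsilon|\omega|}
\int_{\R_+^m}\Delta(s)^{2\tau}\prod_ls_l^{\tau-1}\ee^{f(s_l)}\,\dd s\,\Lambda_m(\dd\omega),
\end{equation}
where $f(s)=-\varepsilon s+\log|w_m(v_0+s;\omega)|$.

\textbf{Step 2. Removing the singularity at $s=0$.}
We claim that, up to an admissible factor, the inner integral in
\eqref{eq:step1} is at most
\begin{equation}\label{eq:step2}
\int_{(-1/8,\infty)^m}\Delta(s)^{2\tau}\prod_l\left(\tfrac32+s_l\right)^\tau\ee^{f(s_l)}\,\dd s .
\end{equation}
This is clear if $\tau\ge1$, so let $\tau<1$. By \eqref{eq:split}, on
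$(-1/8,\infty)$ we have
\[
|f'|\le\frac1\delta\defeq\frac{C\tau(m+X)}\eta=Cm_*^2\left(1+\frac Xm\right).
\]
Order the variables increasingly. Consider the region where exactly $j$
of them lie in $(0,\delta)$, and fix the others. Each of the others has
$s_l^{\tau-1}\le1/\delta$. We move the first $j$ variables to
$(-5\delta,0)$. This increases their distances to the others, and changes
each $\ee^{f(s_l)}$ by a factor of at most $\ee^6$. Before the move, their
own integral is at most
\[
\int_{0<s_1<\cdots<s_j<\delta}\prod_{l\le j}s_l^{\tau(2l-1)-1}\,\dd s
=\frac{\delta^{\tau j^2}}{\tau^jj!^2}.
\]
After the move, Jensen's inequality and
$\int_0^1\!\int_0^1\log|s-t|\,\dd s\,\dd t=-3/2>-\log5$ give
\[
\int_{-5\delta<s_1<\cdots<s_j<0}\Delta(s)^{2\tau}\,\dd s
\ge\frac{\delta^{j+\tau j(j-1)}}{j!}.
\]
The ratio of these two quantities is at most
$\delta^{-j}\tau^{-j}/j!\le\delta^{-j}\ee^{1/\tau}$. The new regions are
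disjoint for different $j$. The total loss is therefore at most
$\ee^{6m+1/\tau}\delta^{-m}$, which is admissible since $1/\tau\le m$.

\textbf{Step 3. Moving $v$ to the real axis.}
Fix $s\in(-1/8,\infty)^m$ and put $U(v)=\sum_l\log|w_m(v+s_l;\omega)|$. By
\eqref{eq:split}, $U$ is subharmonic near the closed half-disc
$\{|v-1|\le1/4,\ \Im v\le0\}$. On this half-disc
$|v+s_l-a_i|\le(1+1/\eta)|v_0+s_l-a_i|$, and so
\[
U(v)\le U(v_0)+C\tau m(m+X)\log m_* .
\]
Seen from $v_0$, the circular arc has harmonic measure $p\le C\eta\le1/2$.
Let $\varpi$ be the harmonic measure restricted to the diameter
$[3/4,5/4]$ and normalised to have mass one. It does not depend on $s$
or $\omega$. Subharmonicity gives
\[
U(v_0)\le\int U\,\dd\varpi+\frac p{1-p}\,C\tau m(m+X)\log m_* .
\]
Since $\eta\tau m=\tau_+$, Jensen's inequality yields
$\ee^{U(v_0)}\le\mathcal E\int\ee^{U(v)}\varpi(\dd v)$.

\textbf{Step 4. Application of the Palm formula.}
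Insert Steps 2 and 3 into \eqref{eq:step1}. For fixed $v\in[3/4,5/4]$, put
$u_l=v+s_l>1/2$ and $\tilde\omega=u\cup\omega$. Then
\begin{gather*}
X\le X(\tilde\omega),\qquad m\le3X(\tilde\omega),\\
\prod_l\left(\tfrac32+s_l\right)^\tau\le\ee^{\tau X(\tilde\omega)},\qquad
\ee^{-\varepsilon T}\le\ee^{\tau_+m-\varepsilon|\tilde\omega|}.
\end{gather*}
Apply \eqref{eq:palm}. The number of ways to choose $m$ rows of
$\tilde\omega$ exceeding $1/2$ is at most $2^{3X(\tilde\omega)}$. Dropping
the tilde, we obtain
\[
|\mathcal G_m(x)|\le\int_{\{X\ge m/3\}}
\exp\left(C_3\tau_+X\log m_*-\varepsilon|\omega|\right)\Lambda_0(\dd\omega),
\]
with $C_3\ge1$.

Let $q=\tau m/(C_4\log^5m_*)$, where $C_4\ge1$ is chosen below. For $m_*$
large we have $q\ge2C_3\tau_+\log m_*$. On the domain of integration,
$C_3\tau_+X\log m_*\le qX-qm/6$ and $|\omega|\ge m/3$.
Lemma~\ref{lem:moment} for $\Pi_0$ gives
\[
|\mathcal G_m(x)|\le\ee^{-qm/6}\int_{m/3}^\infty
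\exp\left(\frac{Cq^2}\tau\log^5(3+\tau_-k)-\varepsilon k\right)\frac{\dd k}k .
\]
If $\tau_-k\le m_*^5$, the first term in the exponent is at most $qm/12$,
provided $C_4$ is large enough. If $\tau_-k>m_*^5$, it is at most
$\varepsilon k/2$ for $m_*$ large, because
\[
\frac{q^2}\tau\le\tau m^2,\qquad
\varepsilon k=\tau m^2\,\frac{\tau_-k}{4m_*^4}\ge\frac{\tau m^2}4(\tau_-k)^{1/5}.
\]
Hence $|\mathcal G_m(x)|\le6(\varepsilon m)^{-1}\ee^{-qm/12}\le24m_*\ee^{-qm/12}$.
The prefactor is absorbed in the exponential since $\tau m^2\ge m_*^2$.
\end{proof}

Next we identify the sum on the imaginary axis.

\begin{prop}\label{prop:sum}
For every $y>0$, we have
$\sum_{m\ge0}\mathcal G_m(\ii y)=\mathcal G(\ii y)$.
\end{prop}

\begin{proof}
Here constants depend on $\tau$ and $m$. In \eqref{eq:rotated} take
$x=\ii y$ and $v=1-\ii\eta$ with $0<\eta\le1$. For $\Re u\ge1$ we have
$-\Re g_\omega(u)\le X(\omega)$. This bounds the factors $w_m$, and also
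$\ee^{(1-\tau)g_\omega(v)}$ when $\tau\ge1$. When $\tau<1$,
\eqref{eq:flat} gives $|\ee^{(1-\tau)g_\omega(v)}|\le\ee^{CX}\Xi$. The
integrand is thus dominated by
\[
C(m+T)^2\ee^{-yT/2}\ee^{CX}\,\Xi\,\Delta(s)^{2\tau}\prod_ls_l^{\tau-1},
\]
which is integrable by Lemma~\ref{lem:singular}. Letting
$\eta\downarrow0$, we find that \eqref{eq:rotated} holds at $v=1$.

Put $u_l=1+s_l$ and $\tilde\omega=u\cup\omega$. Then $m+T=|\tilde\omega|$ and
\[
\left|\ee^{(1-\tau)g_\omega(1)}\right|\prod_ls_l^{\tau-1}
=\left|\ee^{(1-\tau)g_{\tilde\omega}(1)}\right| .
\]
Let $n$ be the number of rows of $\tilde\omega$ exceeding $1$, and let
$J\subset\{1,\ldots,n\}$ be the set of ranks of $u_1,\ldots,u_m$ among
them. The number of pairs $(i,l)$ with $a_i(\omega)>u_l$ is
$I=\sum_{j\in J}(j-1)-m(m-1)/2$. By \eqref{eq:phase}, the total phase in
\eqref{eq:rotated} is
\[
\ee^{-\ii\pi\tau m^2}\ee^{\ii\pi(1-\tau)(n-m)}\ee^{-2\pi\ii\tau I}
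=\ee^{\ii\pi(1-\tau)n}\prod_{j\in J}\left(-\ee^{-2\pi\ii\tau(j-1)}\right).
\]
The Palm formula \eqref{eq:palm} therefore gives
\[
\mathcal G_m(\ii y)=\tau\int|\omega|^2\ee^{-y|\omega|}\ee^{(1-\tau)g_\omega(1)}
\sum_{\substack{J\subset\{1,\ldots,n\}\\|J|=m}}
\prod_{j\in J}\left(-\ee^{-2\pi\ii\tau(j-1)}\right)\Lambda_0(\dd\omega),
\]
where now $n=\#\{i:a_i(\omega)>1\}$. For $m=0$ this is just
\eqref{eq:rotated}. Since $2^n\le\ee^{X(\omega)}$, Lemma~\ref{lem:singular}
allows us to sum over $m$ under the integral. By \eqref{eq:sieve} the
inner sums add up to $\one_{n=0}$, and we obtain $\mathcal G(\ii y)$.
\end{proof}

The main results now follow.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The statements about $F_m$ and $B_m$ are in Proposition~\ref{prop:borel}.
By Proposition~\ref{prop:high}, the series $\sum_m\mathcal G_m$ converges
absolutely and locally uniformly on $\{x\ne0:0\le\arg x\le2\pi/3\}$. Its
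sum is continuous there and holomorphic in the interior. By
Proposition~\ref{prop:sum} and the identity theorem, it equals
$\mathcal G$ in the interior. Proposition~\ref{prop:structure} then gives
$\mathfrak h_\beta(r)=2\Re\sum_{m\ge0}\mathcal G_m(2\pi r)$, which is
\eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
For real $t$ we have $|\log(1+\ii t)|\le|t|$ and
$|g_\omega(t-\ii x)|\le|\omega|/x$. So $\Phi_m(\ii/x)=\ee^\zeta$ with
$|\zeta|\le3L_mT/x$. For $x\ge6L_m$, the Gamma law of $T$ gives
\begin{equation}\label{eq:Fbound}
|F_m(x)-1|\le(1-3L_m/x)^{-d_m}-1,
\end{equation}
which implies (a). Part (b) is contained in Proposition~\ref{prop:high}.

For (c), note that $1/|\Gamma(1-u)|\le\Gamma(1+u)\le(1+u)^u$ for $u\ge0$.
Hence $A_m\le L_m^{d_m}$ for $m\ge1$. Put $R=x/\tau_+$. For $m\ge1$ with
$6(1+m_*)\le R$, the bound \eqref{eq:Fbound} gives
\begin{equation}\label{eq:low}
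|\mathcal G_m(x)|\le\left(\frac{2L_m}x\right)^{2\tau m^2}=\ee^{-f(m)},
\qquad f(m)\defeq2\tau m^2\log\frac R{2(1+\tau_-m)} .
\end{equation}
In this range $f'(m)\ge(4\log3-2)\tau m\ge2\tau m$. Therefore, for $m\ge M$
in this range,
\begin{equation}\label{eq:geometric}
|\mathcal G_m(x)|\le\ee^{-f(M)-2\tau M(m-M)} .
\end{equation}
For the remaining $m$ we have $m_*\ge R/7$, while $M_*\le\sqrt R$ and
$R\ge C_0$. If $C_0$ is large, then
\[
f(M)+2\tau Mm\le\frac{\tau_+}{\tau_-}\left(2R\log R+2\sqrt R\,m_*\right)
\le\frac{\tau_+}{\tau_-}\,\frac{m_*^2}{C_2\log^5m_*}
=\frac{\tau m^2}{C_2\log^5m_*}.
\]
By Proposition~\ref{prop:high}, \eqref{eq:geometric} holds for these $m$
too. Summing it and using $(1-\ee^{-u})^{-1}\le1+1/u$ proves (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:crossover}]
For (a) we have $\tau\ge2/\beta_0>1$ and $x/\tau=\pi\beta r\to\infty$.
Theorem~\ref{thm:uniform} with $m=0$ and $M=1$ gives, with absolute
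constants,
\[
\frac{x^2}{2\tau}\,\mathfrak h_\beta(r)
=-1+O\left(\frac\tau x\right)+O\left(\tau\left(\frac{4\tau}x\right)^{2\tau-2}\right).
\]
Both errors tend to zero uniformly in $\tau\ge2/\beta_0$.

For (b) we have $\tau\le1$, and $x$ exceeds a large absolute constant.
Write $t=\tau m^2$, so that
$\mathfrak q^{m^2}=\ee^{-2\gamma_{\mathrm E}t}x^{-2t}$. We claim that
\begin{equation}\label{eq:theta}
\left|\mathcal G_m(x)-\mathfrak q^{m^2}\ee^{\ii mx}\right|
\le C\left(\tau+\frac1x\right)t\,x^{-t},\qquad1\le m\le\frac{x^{1/3}}\tau .
\end{equation}
Suppose first that $\tau m\le1/2$. Pair $\Gamma(1+j\tau)$ with
$\Gamma(1-j\tau)$ for $j<m$, so that their quadratic Taylor terms cancel.
This gives
\[
\log A_m+2\gamma_{\mathrm E}t=O\left(\tau^2m^2+\tau^3m^4\right)=O\left(\tau t(1+t)\right),
\]
which is also $O(t)$. By Theorem~\ref{thm:uniform}(a),
\[
\left|A_m\ee^{2\gamma_{\mathrm E}t}F_m(x)-1\right|\le C(\tau+1/x)\,t\,\ee^{Ct},
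\]
and \eqref{eq:theta} follows. If $1/2<\tau m\le x^{1/3}$, then
$4\tau t>1$. Both $\mathfrak q^{m^2}$ and, by \eqref{eq:low},
$|\mathcal G_m(x)|$ are at most $x^{-t}$. This proves the claim.

The term $\mathcal G_0$ is $O(x^{-2})$. So are the tails of both series over
$m>x^{1/3}/\tau$; for the $\mathcal G_m$ this is
Theorem~\ref{thm:uniform}(c). Finally,
\[
\sum_{m\ge1}\tau m^2x^{-\tau m^2}\le\frac C{\log x}\,(\tau\log x)^{-1/2}
\le\frac C{\log x}\sum_{m\in\Z}\mathfrak q^{m^2},
\]
because $\sum_{m\in\Z}\ee^{-um^2}\ge\sqrt{\pi/u}$ by Poisson summation.
Summing \eqref{eq:theta} in \eqref{eq:main} completes the proof.
\end{proof}

\end{document}
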